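\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\A{\mathcal A}
\def\Abar{\overline{\mathcal A}}
\def\M{\mathcal M}
\def\Mbar{\overline{\mathcal M}}
\def\Rbar{\overline{\mathcal R}}
\def\PP{\mathcal P}
\def\EE{\mathbb E}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\Ex{\mathsf E}
\def\br{\mathrm{br}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\SL}{SL}

\title{Periods of cusp forms and the class of the Prym locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

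\begin{document}

\begin{abstract}
We show that the class of the Prym locus in the moduli space $\A_g$ of principally polarized abelian varieties is non-tautological, in cohomology and hence in the Chow ring, for every $g\geq 8$. For $g=12$ and $g\geq14$ it stays non-tautological after all product loci are removed. The obstruction is a modular symbol of weight $2g$, read off from the boundary stratum of torus rank two. We evaluate it in closed form for the Prym locus and find that it pairs nontrivially with every Hecke eigenform.
\end{abstract}

\maketitle

\section*{Introduction}

The tautological ring of $\A_g$ is the subring of the Chow ring, or of cohomology, generated by the Chern classes $\lambda_i$ of the Hodge bundle $\EE$. Its structure was determined by van der Geer \cite{vdG}. Deciding whether a given subvariety has a tautological class is much harder. Canning, Oprea and Pandharipande \cite{COP} showed that $[\A_1\times\A_5]$ is non-tautological in the Chow ring, and Iribar L\'opez \cite{IL} proved the same for $[\A_1\times\A_{g-1}]$ when $g=12$ or $g\geq16$ is even. These product cycles are related to modular forms of weight $2g$ \cite{GL,IL}.

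The most classical subvarieties of $\A_g$ are the loci of Jacobians and of Prym varieties. Let $\PP_g\subseteq\A_g$ be the closure of the locus of Prym varieties of \'etale double covers of curves of genus $g+1$. It equals $\A_g$ for $g\leq5$ and has dimension $3g$ for $g\geq5$. Faber \cite{Faber} gave an algorithm for the projection of the Jacobian class to the tautological ring, and Len, Molcho and Nabijou \cite{LMN} recently gave one for the Prym class. To our knowledge, there was no $g$ for which $[\PP_g]$ was known to differ from its projection.

\begin{thmA}
For every $g\geq8$, the class $[\PP_g]\in H^*(\A_g)$ is non-tautological. If $g=12$ or $g\geq14$, its restriction to the open locus $\A_g^{\mathrm{ind}}$ of indecomposable abelian varieties is also non-tautological.
\end{thmA}

\begin{remark}
In cohomology, the bound $g\geq8$ is sharp. Algebraic classes on $\A_g$ lift to the intersection cohomology of the Satake compactification. For $g=6$ and $g=7$, this is tautological in degrees less than $10$ and $18$ respectively \cite{HT,CPT}, while $[\PP_g]$ has degree $6$ and $14$. Those computations rest on Arthur's classification; the proof of Theorem~A does not. We do not decide whether $[\PP_6]$ and $[\PP_7]$ are tautological in the Chow ring.
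\end{remark}

Since $\A_g$ is not compact, we need a functional on the cohomology of a compactification that kills both the tautological classes and the classes supported on the boundary. For moduli of curves, such a test is carried out in \cite{ACC}, extending \cite{GP,vZ}: one restricts a cycle to a boundary stratum and extracts a component that comes from cusp forms. There, the cusp forms appear as holomorphic forms on the stratum. Here they appear through their periods. To a cycle $Z$ of dimension $3g-5$ we attach a binary form $w_Z$, by integrating theta classes over the stratum of torus rank two, and we set
\[
\Per_f(Z)=\int_0^{i\infty}f(\tau)\,\tau\,w_Z(\tau,1)\,d\tau,\qquad f\in S_{2g}(\SL_2(\ZZ)).
\]
Tautological classes have $w_Z=0$. Boundary classes produce Manin's three-term relations \cite{Manin}, so their periods vanish as well. Theorem~A then follows from an exact formula.

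\begin{thmB}
Let $g\geq6$, and let $f=q+a_2q^2+\cdots\in S_{2g}(\SL_2(\ZZ))$ be a Hecke eigenform. Put $N=4^{g-2}$ and $\nu=N+(2-a_2)/4$. Then
\[
\Per_f\big(\ch_5(\EE)\cdot[\PP_g]\big)=c_g\,L(f,2g-2)\left[(g-1)\Big(2+\frac N4-\frac{2\nu}{15}\Big)-\frac{992}{1575}\Big(1-\frac{16}N\Big)\nu\right],
\]
where $c_g\neq0$ depends only on $g$.
\end{thmB}

\begin{remark}
For $g=6$ we have $f=\Delta$, $N=256$ and $\nu=525/2$, and the bracket equals $155-155=0$. This agrees with the previous remark and gives an independent check of the constants.
\end{remark}

We work over $\mathbb C$, with Deligne--Mumford stacks and rational coefficients. Throughout,
\[
g\geq6,\qquad h=g-2,\qquad N=4^h,\qquad \Lambda=\lambda_h\lambda_{h-1}.
\]

\section{Preliminaries on the boundary of torus rank two}

In this section, we construct $\Per_f$ and explain how to evaluate it on a pushforward.

\subsection{Integrals against $\Lambda$}

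Call a cohomology class on a smooth stack \emph{pure} if it extends to one, and hence every, smooth compactification. Two extensions differ by Gysin images from the boundary \cite{Deligne}.

Let $V$ be smooth, with a proper map to $\A_h$, and let $\gamma$ be a pure class on $V$. Choose a smooth compactification of $V$ mapping to a toroidal compactification of $\A_h$, and extend $\gamma$. The class $\lambda_h$ vanishes on the boundary, so $\int_V\gamma\Lambda$ is independent of these choices, as in \cite{CMOP}.

We use three standard facts. First, $\Lambda=(-1)^{h-1}(2h-1)!\ch_{2h-1}(\EE)$. Second, $\Lambda$ vanishes on a product of two families of positive relative dimensions adding up to $h$. Both follow from Mumford's relation $c(\EE)c(\EE^\vee)=1$. Third, the symmetric theta class on the universal family over $\A_h$, trivialized along the zero section, satisfies $\theta^{h+1}=0$ \cite{DM}.

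\subsection{Periods of a cycle}

Let $\Abar_g$ be a smooth toroidal compactification that agrees with the perfect cone compactification in torus rank at most two. We recall its structure there \cite[Chapter IV]{FC}, \cite{EGH}. A point of torus rank two gives an extension of some $B\in\A_h$ by a two-dimensional torus. Each branch of the boundary through the point corresponds to a primitive cocharacter of the torus, up to sign. There are either two branches $u,v$, or three branches $u,v,u+v$, where $u,v$ is a basis of the cocharacter lattice.

Let $S$ be the stack of points of torus rank two together with an ordered pair $(u,v)$ of cocharacters representing two distinct branches. It is smooth, proper over $\A_h$, and unramified of codimension two over $\Abar_g$. Let $D_u,D_v\in H^2(S)$ be the first Chern classes of the normal bundles of the two branches. Let $T_\pm\subset S$ be the divisor on which $u\pm v$ is a third branch.

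The character taking the values $a,b$ on $u,v$ determines an extension class in $B^\vee=B$. Let $\theta(a,b)\in H^2(S)$ be the pullback of $\theta$ along this section. The toric coordinate attached to the square of the character gives the relation
\begin{equation}\label{eq:toric}
-2\theta(a,b)=a^2D_u+b^2D_v+(a+b)^2[T_+]+(a-b)^2[T_-].
\end{equation}

\begin{definition}
Let $Z\in H^*(\Abar_g)$ have the degree of a cycle of dimension $3g-5$. Set
\[
w_Z(a,b)=\int_S Z\,\frac{\theta(a,b)^h}{h!}\,\Lambda .
\]
For $f\in S_{2g}(\SL_2(\ZZ))$ and a binary form $w$ of degree $2h$, put
\[
I_f(w)=\int_0^{i\infty}f(\tau)\,\tau\,w(\tau,1)\,d\tau,
\]
and define $\Per_f(Z)=I_f(w_Z)$.
\end{definition}

\begin{proposition}\label{prop:period}
The number $\Per_f(Z)$ depends only on $Z|_{\A_g}$. It vanishes if $Z|_{\A_g}$ is tautological.
\end{proposition}

\begin{proof}
If $Z$ is a polynomial in the $\lambda_i$, then on $S$ the class $Z\Lambda$ is pulled back from $\Abar_h$ and has degree $\dim\A_h+h+1$. Hence $w_Z=0$.

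It remains to treat the Gysin image $Z$ of a class $Y$ on the normalization of the boundary. Write $Y_u,Y_v,Y_\pm$ for the pullbacks of $Y$ along the various branches. Then
\[
Z|_S=Y_uD_u+Y_vD_v+Y_+[T_+]+Y_-[T_-].
\]
Differentiating $\theta(a,b)^{h+1}=0$ and using \eqref{eq:toric}, we get
\begin{align*}
\theta(a,b)^h\big(aD_u+(a+b)[T_+]+(a-b)[T_-]\big)&=0,\\
\theta(a,b)^h\big(bD_v+(a+b)[T_+]-(a-b)[T_-]\big)&=0.
\end{align*}
Use these to eliminate $D_u$ and $D_v$, and identify $T_-$ with $T_+$ by $v\mapsto-v$. The result is $ab\,w_Z(a,b)=R(a,b)-R(a,-b)$, where, with $c=-a-b$,
\[
R(a,b)=\int_{T_+}\big(bc\,Y_u+ca\,Y_v+ab\,Y_+\big)\frac{\theta(a,b)^h}{h!}\Lambda .
\]
Cyclic permutation of $(u,v,-u-v)$ is an automorphism of $T_+$, so $R(a,b)=R(b,c)$. Since $R$ has degree $2g-2$, the form $f(\tau)R(\tau,1)\,d\tau$ is invariant under $\tau\mapsto-1/(\tau+1)$. Its integrals along the three sides of the ideal triangle $(\infty,0,-1)$ are therefore equal. They sum to zero, so each vanishes. The same argument applies to $R(a,-b)$ and the triangle $(\infty,0,1)$.
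\end{proof}

Thus $\Per_f$ is defined on pure classes on $\A_g$. To compute it, let $W$ be a smooth proper stack carrying a semiabelian scheme that is generically a principally polarized abelian $g$-fold. Let $p\colon W^\circ\to\A_g$ be the resulting proper map on the locus of torus rank zero. Assume that the locus $W_2$ of torus rank two has codimension at least two. A \emph{framing} of a point of $W_2$ is a basis $(u,v)$ of the cocharacter lattice. It determines $\theta(a,b)$ as above.

\begin{lemma}\label{lem:push}
Let $X\in H^*(W)$ have the degree of a cycle of dimension $3g-5$. Then $p_*X$ has an extension $Z$ such that
\[
w_Z(a,b)=\sum_F m_F\int_F X\,\frac{\theta(a,b)^h}{h!}\Lambda,\qquad m_F\in\QQ,
\]
a finite sum over the components $F$ of dimension $\dim W-2$ of the stack of framed points of $W_2$.

Suppose that a component of $W_2$ is generically the transverse intersection of two boundary branches, whose monodromies are the primitive transvections in a basis $e_1,e_2$. Then over this component $m_F=1$ for the eight framings $(\pm e_1,\pm e_2)$, $(\pm e_2,\pm e_1)$, and $m_F=0$ for all others.
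\end{lemma}

\begin{proof}
Let $W'$ be the normalized closure of the graph of $p$ in $W\times\Abar_g$, and let $Z$ be the pushforward of $X\cap[W']$. The refined pullback of $[W']$ along $S\to\Abar_g$ is a cycle of dimension $\dim W-2$. Push it forward to the stack of framed points of $W_2$, where it becomes a combination of the $[F]$. The classes $X$, $\theta(a,b)$ and $\Lambda$ are all defined on that stack, so the projection formula gives the first claim.

In the second situation, the monodromy cone belongs to the fan. So $p$ extends near the generic point, and it pulls the branches $e_1,e_2$ back to the two given branches with multiplicity one.
\end{proof}

\subsection{Some periods}

Define
\[
U(a_1,\dots,a_j)=(2h)!\,[y^{2h}]\prod_{i=1}^j(\cosh a_iy-1).
\]
Let $f$ be a normalized eigenform, let $\nu$ be as in Theorem~B, and put $\ell=\int_0^{i\infty}f(\tau)\tau^{2h+1}d\tau$. Up to a nonzero factor depending only on $g$, this is $L(f,2g-2)$. The Euler product converges at $2g-2$, so $\ell\neq0$.

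\begin{lemma}\label{lem:values}
The functional $I_f$ is invariant under exchanging $a$ and $b$. It takes the following values:
\[
\begin{array}{c|ccccc}
w&U(a)=a^{2h}&U(a,a)&U(a,b)&U(a,a,b)&U(a,a,b,b)\\ \hline
I_f(w)/\ell&1&N/2-2&0&-\nu&4\nu
\end{array}
\]
\end{lemma}

\begin{proof}
The symmetry comes from $\tau\mapsto-1/\tau$. For $k=1,2$, let $w_k$ be the average of the two forms $(ka\pm b)^{2h}$. For each sign, split the path of integration at the cusp $\mp1/k$. After a translation, the parts from $\mp1/k$ to $\infty$ average to
\[
k^{2h}\int_0^{i\infty}f(\tau+1/k)\,\tau^{2h+1}d\tau .
\]
For $k=1$ this is $\ell$. For $k=2$ it is $(N-2\nu)\ell$, because the Euler polynomial $1-a_22^{-s}+2^{2g-1-2s}$ equals $\nu/N$ at $s=2g-2$. After $\tau\mapsto-1/\tau$ and a translation, the parts from $0$ to $\mp1/k$ average to $\ell$.

Now $U(ka,b)=w_k-(ka)^{2h}-b^{2h}$, so $I_f(U(a,b))=0$ and $I_f(U(2a,b))=-2\nu\ell$. The table follows from homogeneity and the identity
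\[
(\cosh x-1)^2=\tfrac12(\cosh2x-1)-2(\cosh x-1).\qedhere
\]
\end{proof}

\section{Theta classes and Hodge integrals}

In this section, we compute the integrals that Lemma~\ref{lem:push} will produce. We write $a_I=\sum_{i\in I}a_i$, and $\Ex$ for an expected value. For two markings, or the two branches of a node, put
\[
e_k=\sum_{r+s=k-1}(-1)^r\psi^r\psi'^s,\qquad e=e_5.
\]
For odd $k$, the terms of the string equation that lower an exponent in $e_k$ cancel in pairs.

\subsection{Jacobians}

Give the markings of $\Mbar_{h,n}$ weights $a_i$ with sum zero, and pull $\theta$ back along the section $\sum a_ip_i$. By Hain's formula \cite{Hain},
\[
\langle X\rangle_{a}:=\int X\,\frac{\theta^h}{h!}\Lambda=\int_{\Mbar_{h,n}}X\,\mathrm{DR}_h(a)\,\Lambda .
\]
This is a polynomial in the weights. We set $C=\langle1\rangle_{(1,-1)}=|B_{2h}|/(2h\,(2h)!)$; see \cite[Section 3.2]{JPPZ}.

After multiplication by $\Lambda$, only rational-tail divisors survive in the splitting formula of Buryak, Shadrin, Spitz and Zvonkine \cite[Theorem 4]{BSSZ}. It becomes
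\begin{equation}\label{eq:BSSZ}
(2h-2+n)\,a_1\psi_1\mathrm{DR}_h(a)\,\Lambda=\sum_\delta\rho_\delta\,a_\delta\,\iota_{\delta*}(\mathrm{DR}_h\times1)\,\Lambda .
\end{equation}
Here $a_\delta$ is the total weight of the markings on the component containing $p_1$. The number $\rho_\delta$ is $2g'-2+n'$, where the other component has genus $g'$ and $n'$ special points. On the genus $h$ component, the node carries the total weight of the tail.

\begin{lemma}\label{lem:T}
Let $A=a_1+\dots+a_n$ and $T(a_1,\dots,a_n)=\langle\psi_0^{n-1}\rangle_{(-A,a_1,\dots,a_n)}$. Then
\[
T(a_1,\dots,a_n)=hC\int_0^1\Ex\Big[\Big(\sum_ia_i(\beta_i-v)\Big)^{2h}\Big]\frac{dv}{v(1-v)},
\]
where the $\beta_i\in\{0,1\}$ are independent with mean $v$.
\end{lemma}

\begin{proof}
For $n=1$ both sides equal $CA^{2h}$. For $n\geq2$, equation \eqref{eq:BSSZ} gives
\[
(2h-1+n)A\,T=\sum_{i<j}(a_i+a_j)\,T_{ij}+2hC\sum_ja_j^{2h+1},
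\]
where $T_{ij}$ is obtained by replacing $a_i,a_j$ by their sum. We check this recursion for the proposed formula, which reads
\[
T=hC\sum_{I\subseteq\{1,\dots,n\}}\int_0^1y_I^{2h}m_I\,dv,\qquad y_I=a_I-vA,\quad m_I=v^{|I|-1}(1-v)^{n-|I|-1}.
\]
Passing to $\sum(a_i+a_j)T_{ij}$ multiplies the integrand indexed by $I$ by
\[
\frac{(|I|-1)a_I}{v}+\frac{(n-|I|-1)(A-a_I)}{1-v}=(n-2)A+y_I\frac{m_I'}{m_I}.
\]
Integration by parts turns the sum into $(2h-1+n)AT$ plus boundary terms. These come from $|I|=1$ at $v=0$ and from $|I|=n-1$ at $v=1$, and they total $-2hC\sum a_j^{2h+1}$.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $X$ be a polynomial in the $\psi$-classes of markings of weight zero, and let $w(a,b)=\langle X\rangle_{(0,\dots,0,a,-a,b,-b)}$. Then $I_f(w)=2w(1,0)\,\ell$.
\end{lemma}

\begin{proof}
More generally, let $X$ be a monomial in the $\psi$-classes of markings with weights $c_1,\dots,c_m$, and let the other markings have weights $a_1,\dots,a_n$. We claim that
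\begin{equation}\label{eq:shape}
\langle X\rangle_{(c,a)}=\sum_{I\subseteq\{1,\dots,n\}}F_{|I|}(a_I)\qquad\text{for some }F_k\in\QQ(c)[x].
\end{equation}
If $X=1$, the integral vanishes unless $m+n=2$, and the claim is clear. Otherwise apply \eqref{eq:BSSZ} at a marking that occurs in $X$, say with weight $c_1$. Consider the tail carrying the weights $(a_j)_{j\in J}$ and $(c_k)_{k\in K}$. Its term is $(a_J+c_K)/c_1$, times a constant depending only on $|J|$ and $K$, times an integral of a monomial of lower degree. In that integral we count the node among the markings without $\psi$-classes. By induction, it is a sum of polynomials in $a_I$ over the sets $I$ that contain $J$ and over the sets $I$ that avoid $J$. In each of the two sums, the polynomial depends only on $|I|$, $|J|$ and $K$. For fixed $I$, the sum of $a_J+c_K$ over all $J\subseteq I$ of a given size is linear in $a_I$. The same holds for $J\subseteq I^c$, since $a_{I^c}=-a_I-\sum c_k$. This proves \eqref{eq:shape}.

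Write $a_i=a_i'-\frac1n\sum c_k$, so that $\sum a_i'=0$. By \eqref{eq:shape}, the polynomial $\langle X\rangle$ lies in the $\QQ(c)$-span of the sums $\sum_{|I|=k}(a'_I)^d$. Its value at $c=0$ therefore lies in their $\QQ$-span. For $a'=(a,-a,b,-b)$, it follows that $w$ is a combination of $a^{2h}+b^{2h}$ and $U(a,b)$. The lemma holds for both by Lemma~\ref{lem:values}.
\end{proof}

\subsection{Double covers}

Let $\Rbar_{\gamma,n}$ be the smooth compactification, by twisted covers, of the space of connected \'etale double covers of $n$-pointed curves of genus $\gamma$. Let $\Rbar^{\br}_{\gamma,n}$ be its analogue for covers branched at two further markings $q,q'$. Each of the $n$ markings comes with a lift $p_i$ to the cover. We normalize integrals so that the maps to the moduli spaces of curves have degrees $4^\gamma-1$ and $4^\gamma$. In other words, we sum over covers and average over lifts. The $\psi$- and $\kappa$-classes are those of the base curve, and boundary divisors carry the multiplicities with which they are pulled back from the moduli space of curves.

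A node of the base is \emph{twisted} if the cover is ramified there. A component is \emph{split} if the cover of its normalization is trivial. The generalized Prym variety \cite{Beauville} has torus rank
\begin{equation}\label{eq:rank}
\#\{\text{untwisted nodes}\}-\#\{\text{split components}\}.
\end{equation}
Up to isogeny, its abelian part is the product of the Jacobians of the normalized split components and the Prym varieties of the other normalized components.

Let $\EE^-$ be the Prym Hodge bundle and $\EE^+$ the Hodge bundle of the base curve. For odd $k$, the formulas of Mumford \cite{Mumford} and Chiodo \cite{Chiodo} (see also \cite[Theorem D]{LMN}) read
\begin{equation}\label{eq:GRR}
\begin{aligned}
\ch_k(\EE^+)&=\frac{B_{k+1}}{(k+1)!}\Big(\kappa_k-\sum_{\text{markings}}\psi^k+\sum_{\delta}\delta[e_k]\Big),\\
\ch_k(\EE^-)&=\ch_k(\EE^+)+\frac{(2^{-k}-2)B_{k+1}}{(k+1)!}\Big(-\sum_{\text{branch points}}\psi^k+\sum_{\delta\text{ twisted}}\delta[e_k]\Big),
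\end{aligned}
\end{equation}
where $\delta[e_k]$ is the boundary divisor $\delta$ decorated by $e_k$ at the node.

Let $\iota$ be the covering involution. On the locus of torus rank zero, let $\theta(a)$ be the pullback of the Prym theta class along $D=\sum a_i(p_i-\iota p_i)$. The weights are now unconstrained. An untwisted divisor $\delta$ meeting this locus has exactly one split component. Let $\sigma=\sum\epsilon_ia_i$, summed over the markings on that component, where $\epsilon_i=\pm1$ records the sheet containing $p_i$. Put $w_\delta=\sigma$ if the node is separating. Put $w_\delta=\sigma/2$ if it is not, which is the case of Wirtinger covers. Then
\begin{equation}\label{eq:theta}
\theta(a)=\frac12\sum_ia_i^2\psi_i-\frac12\sum_\delta w_\delta^2\,\delta .
\end{equation}
Indeed, add a vertical $\QQ$-divisor $V$ to $D$ to make it of multidegree zero. The Prym polarization is half that of the Jacobian of the cover, so $\theta(a)=-\frac14\pi_*(D+V)^2$. We have $\pi_*D^2=-2\sum a_i^2\psi_i$. The correction $V$ has slope $\pm w_\delta$ at each of the two nodes over $\delta$, and slope zero at twisted nodes. It therefore adds $2w_\delta^2\delta$.

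\begin{proposition}\label{prop:etale}
On $\Rbar_{h+1,k+1}$, with markings $p_0,\dots,p_k$ of weights $0,a_1,\dots,a_k$, we have
\[
\int\psi_0^{k+2}\,\frac{\theta^h}{h!}\Lambda=\frac{hC}4\sum_{\emptyset\neq J\subseteq\{1,\dots,k\}}A_{|J|}\,U\big((a_j)_{j\in J}\big),
\]
where
\[
A_j=\frac1{j(j+1)}+\frac{2h}{(j+1)(j+2)}+\frac1N\Big(1+\frac{2h}3\Big).
\]
\end{proposition}

\begin{proof}
Give $p_0$ a variable weight $a_0$. Multiply the relation $\theta^h\,\partial\theta/\partial a_0=0$ by $\psi_0^{k+1}\Lambda$ and expand it using \eqref{eq:theta}. A separating divisor with $p_0$ on its split side contributes zero. If that side has genus $0$, this is because $\psi_0^{k+1}$ vanishes on it. If it has genus $h$, the integrand is pulled back from it and exceeds its dimension. For the other genera, $\Lambda=0$.

On a Wirtinger divisor, the Prym variety is the Jacobian of the normalization, and both branches of the node have weight $-\sigma/2$. Choose the sheets so that $\sigma=a_0+\sigma_0$, where $\sigma_0=\sum_{i\geq1}\epsilon_ia_i$ has independent uniform signs. The gluing map has degree two, and $\partial(w_\delta^2/2)/\partial a_0=\sigma/4$. Hence
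\[
a_0\int\psi_0^{k+2}\frac{\theta^h}{h!}\Lambda=\frac18\,\Ex\Big[\sigma\,T\Big(\epsilon_1a_1,\dots,\epsilon_ka_k,-\frac\sigma2,-\frac\sigma2\Big)\Big].
\]
Apply Lemma~\ref{lem:T}. Let $\beta$ be the average of the last two Bernoulli variables, and put $Y=\sum_{i=1}^k\epsilon_ia_i(\beta_i-\beta)$. The sum in Lemma~\ref{lem:T} is then $Y-a_0(\beta-v)$. Differentiating at $a_0=0$ shows that the integral we want is
\[
\frac{hC}8\int_0^1\Ex\big[Y^{2h}-2h(\beta-v)\sigma_0Y^{2h-1}\big]\frac{dv}{v(1-v)}.
\]
Condition on $\beta$, and write $U_J=U((a_j)_{j\in J})$. Averaging over the signs gives
\[
\begin{array}{c|c|c|c}
\beta&\text{probability}&\Ex[Y^{2h}]&\Ex[\sigma_0Y^{2h-1}]/\Ex[Y^{2h}]\\ \hline
0&(1-v)^2&\sum_Jv^{|J|}U_J&1\\
1&v^2&\sum_J(1-v)^{|J|}U_J&-1\\
1/2&2v(1-v)&N^{-1}\sum_JU_J&2(2v-1)
\end{array}
\]
For $|J|=j$, the coefficient of $\frac{hC}8U_J$ is therefore
\[
2\int_0^1(1+2hv)(1-v)v^{j-1}dv+\frac2N\int_0^1\big(1+2h(2v-1)^2\big)dv=2A_j.\qedhere
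\]
\end{proof}

For branched covers, we place $e$ at the markings $q,q'$ and set
\[
[d_1,\dots,d_m]=\int_{\Rbar^{\br}_{h,m}}e\,\Lambda\,\psi_1^{d_1}\cdots\psi_m^{d_m}.
\]
These numbers satisfy the string equation in the $d_i$.

\begin{lemma}\label{lem:LX}
If all $d_i\geq1$ and $\sum(d_i-1)=h-4$, then
\[
[d_1,\dots,d_m]=\mu\,\frac{(2h-1+m)!}{\prod(2d_i-1)!!},\qquad \mu=\frac{4hC}{4725}\Big(1-\frac{16}N\Big).
\]
\end{lemma}

\begin{proof}
Fix $r+s=4$ and put $X=\psi_q^r\psi_{q'}^s\prod\psi_i^{d_i}$ on $\Mbar_{h,m+2}$. Write
\[
G=\frac{(2h-1+m)!}{(2h-1)!\prod(2d_i-1)!!},\quad \alpha_-=(2r-1)!!(2s-1)!!,\quad\alpha_+=(2r+1)!!(2s+1)!!.
\]
We use three evaluations from Liu and Xu \cite{LX}. They are Faber's intersection number formula, Corollary~3.2(ii), and Theorem~4.8(ii) with $a=b=1$:
\begin{gather*}
\int_{\Mbar_{h,m+2}}X\lambda_h\lambda_{h-1}=\frac{|B_{2h}|}{2h}\frac{2G}{N\alpha_-},\qquad
\int_{\Mbar_{h-1,m+4}}Xe_{2h-1}=\frac{4G}{N\alpha_-},\\
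\int_{\Mbar_{h,m+2}}X\Big(-\psi_q^{2h-1}-\psi_{q'}^{2h-1}+\sum_{\delta\text{ separating }q\text{ from }q'}\delta[e_{2h-1}]\Big)=-\frac{G}{N\alpha_+}.
\end{gather*}
The first two are stated there for positive exponents, and extend to $r=0$ or $s=0$ by the string equation.

Apply \eqref{eq:GRR} with $k=2h-1$. A separating node is twisted exactly when it separates $q$ from $q'$. A nonseparating node is twisted for half of the $N$ covers, and its gluing map has degree two. Hence
\begin{align*}
\int_{\Rbar^{\br}_{h,m}}X\Lambda&=\frac{|B_{2h}|}{2h}\,G\left[\frac2{\alpha_-}+\Big(\frac2N-2\Big)\Big(\frac1{\alpha_-}-\frac1{\alpha_+}\Big)\right]\\
&=\frac{|B_{2h}|}{h}\,G\left[\frac1{N\alpha_-}+\frac{1-1/N}{\alpha_+}\right].
\end{align*}
Finally, $\sum_r(-1)^r/\alpha_-=-1/315$ and $\sum_r(-1)^r/\alpha_+=1/4725$.
\end{proof}

\begin{proposition}\label{prop:branched}
On $\Rbar^{\br}_{h,4}$, we have
\[
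\int e\,\frac{\theta(a)^h}{h!}\Lambda=48\mu\,U(a_1,a_2,a_3,a_4).
\]
\end{proposition}

\begin{proof}
Consider a divisor in \eqref{eq:theta} whose split side has positive genus. The class $\Lambda$ vanishes on it unless that genus is $h$. In that case $q,q'$ lie on a rational component. Then $e$ vanishes unless this component carries all four markings, and if it does, $w_\delta=0$. So we may replace $\theta(a)^h$ by the average over signs of $\theta_0(\epsilon a)^h$, where
\[
\theta_0(a)=\frac12\sum_ia_i^2\psi_i-\frac12\sum_{I\subseteq\{1,\dots,4\},\,|I|\geq2}a_I^2\,\delta_{0,I}.
\]

The class $\theta_0$ also makes sense on $\Mbar_{\gamma,4}$ for every $\gamma$. Let $\pi$ forget all markings. Expand $\exp\theta_0$ in rational-tail strata, integrate over the tails, and apply the string equation. This writes $\pi_*\exp\theta_0$ as a combination, independent of $\gamma$, of the classes $\pi_*(\psi_1^{d_1}\cdots\psi_m^{d_m})$ with all $d_i\geq1$. The same steps write our integral as the same combination of the numbers $[d_1,\dots,d_m]$. These classes form a basis of $\QQ[\kappa_0,\kappa_1,\dots]$, and no polynomial relation among the $\kappa_i$ holds on $\M_\gamma$ for all large $\gamma$ \cite{Miller}. We may therefore find the combination by working over $\M_\gamma$.

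There, $\theta_0$ is pulled back from the class $\frac12\sum a_i^2\omega_i-\sum_{i<j}a_ia_j\Delta_{ij}$ on the fibre power of the universal curve. Using $\Delta_{ij}^2=-\omega\Delta_{ij}$, its exponential is a sum over set partitions, in which a block $I$ contributes
\[
\Delta_I\,(-\omega)^{1-|I|}\exp\Big(\frac\omega2\sum_{i\in I}a_i^2\Big)\sum_{\substack{\Gamma\text{ a connected}\\ \text{graph on }I}}\ \prod_{ij\in\Gamma}\big(\exp(a_ia_j\omega)-1\big).
\]
The product of the last two factors is the joint cumulant of the variables $\exp(a_i\xi)$, $i\in I$, where $\xi$ is a centered Gaussian of variance $\omega$. Introduce variables $t_i$ with $t_i^2=0$, and put $V(\xi)=\sum t_i(\cosh a_i\xi-1)$. Since $\pi_*\omega^{k+1}=\kappa_k$ and $\pi_*1=0$, the average over signs of $\pi_*\exp\theta_0(\epsilon a)$ is the coefficient of $t_1t_2t_3t_4$ in $\exp(\sum_{k\geq0}s_k\kappa_k)$, where
\[
\exp\Big(-\sum_ks_k\omega^k\Big)=\Ex\big[\exp(-V(\xi)/\omega)\big]=:\sum_{k\geq0}b_k\omega^k .
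\]
We now make a change of variables familiar from the theory of spectral curves. Define $\xi(z)$, congruent to $z$ modulo the $t_i$, by $z^2=\xi^2+2V(\xi)$. The expectation becomes $\Ex[\xi'(z)]$ with $z$ Gaussian of variance $\omega$, so
\[
\xi(z)=\sum_kb_k\frac{z^{2k+1}}{(2k+1)!!}.
\]
By the formula of Kaufmann, Manin and Zagier \cite{KMZ},
\[
\exp\Big(\sum_ks_k\kappa_k\Big)=\sum_m\frac1{m!}\,\pi_*\prod_{i=1}^m\psi_i\Big(1-\sum_kb_k\psi_i^k\Big).
\]
By Lemma~\ref{lem:LX}, our integral is thus the coefficient of $t_1t_2t_3t_4$ in
\begin{align*}
\mu\sum_m\frac{(2h-1+m)!}{m!}\,[z^{2h-8}]\Big(1-\frac\xi z\Big)^m
&=\mu\,(2h-1)!\operatorname{Res}\frac{z^7\,dz}{\xi^{2h}}\\
&=\frac{\mu\,(2h)!}8\operatorname{Res}\frac{(\xi^2+2V(\xi))^4\,d\xi}{\xi^{2h+1}}.
\end{align*}
That coefficient is $\frac18\cdot2^4\cdot4!\cdot\mu\,U(a_1,\dots,a_4)$.
\end{proof}

\section{Non-tautological Prym classes}

In this section, we assemble these integrals to prove Theorem~B, and then deduce the two parts of Theorem~A.

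\subsection{The Prym class on $\A_g$}

Let $p\colon\Rbar_{g+1}^\circ\to\A_g$ be the Prym map on the locus of torus rank zero. It is proper and generically finite onto $\PP_g$ \cite{Beauville}, so $p_*1$ is a positive multiple of $[\PP_g]$.

\begin{proof}[Proof of Theorem B]
By \eqref{eq:GRR}, on $\Rbar_{g+1}^\circ$ we have
\begin{equation}\label{eq:ch5}
\frac{6!}{B_6}\,p^*\ch_5(\EE)=\kappa_5-\frac{31}{32}\,\delta_B[e]+\delta_W[e]+\sum_{i=1}^g\delta_i[e].
\end{equation}
In our normalization, the twisted divisor $\delta_B$ is the image of $[\Rbar^{\br}_{g,0}]$. The Wirtinger divisor $\delta_W$ is the image of $\frac12[\Mbar_{g,2}]$, and $\delta_i$ is the image of $[\Mbar_{i,1}\times\Rbar_{g+1-i,1}]$. By Proposition~\ref{prop:period}, we may compute the period of each term separately, applying Lemma~\ref{lem:push} to the space that parametrizes it.

By \eqref{eq:rank}, each new node raises the torus rank by at most one. So a stratum $F$ in Lemma~\ref{lem:push} has two new nodes, both untwisted, and no new split component. In particular, a split component can only acquire loops.

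Call a component \emph{null} if it contributes nothing to the abelian part. Because of the factor $\Lambda$, we need only consider strata with exactly one component that is not null. Both $\theta(a,b)$ and $\Lambda$ are pulled back from the moduli of that component. Call a null component \emph{free} if it has genus one and the decoration, $\kappa_5$ or $e$, is pulled back from the other components. A stratum with a free component contributes zero, whatever its multiplicity $m_F$.

In all the strata that survive below, both new nodes are loops. The second part of Lemma~\ref{lem:push} applies to them by the Picard--Lefschetz formula, and the eight framings amount to labelling the four branches. A loop on a split component gives two markings of weights $(a,-a)$ or $(b,-b)$. A loop on a non-split component gives two markings of weights $(a,a)$ or $(b,b)$, and a factor $2$ for the two ways of gluing the cover. We record each period in units of $hC\ell$.

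\smallskip
\emph{The term $\kappa_5$.} If the base curve is reducible, it has a null component of genus one with at most three special points. The class $\kappa_5$ vanishes on the moduli of this component, so the component is free. The irreducible stratum gives $4$ times the integral in Proposition~\ref{prop:etale}, with $k=4$ and weights $(a,a,b,b)$. Put
\[
K=4A_1+(N-4)A_2=\frac{7+4h}3+\frac{N(h+1)}6 .
\]
By Lemma~\ref{lem:values}, the period is
\[
K+4\nu(A_4-A_3)=K-\frac2{15}(h+1)\nu .
\]

\emph{The term $\delta_B[e]$.} The new nodes are untwisted, so $q$ and $q'$ lie on the same component. Suppose the curve is reducible. If that component is rational, it has at most five special points and $e=0$. Otherwise every other component is free. The irreducible stratum gives $4\cdot48\mu\,U(a,a,b,b)$ by Proposition~\ref{prop:branched}. Including the coefficient in \eqref{eq:ch5}, the period is
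\[
-\frac{31}{32}\cdot4\cdot\frac{192}{4725}\Big(1-\frac{16}N\Big)\cdot4\nu=-\frac{992}{1575}\Big(1-\frac{16}N\Big)\nu .
\]

\emph{The term $\delta_W[e]$.} Here $w=\frac12\langle e\rangle_{(0,0,a,-a,b,-b)}$. The string equation gives $w(1,0)=0$, so the period vanishes by Lemma~\ref{lem:zero}.

\smallskip
\emph{The terms $\delta_i[e]$.} The semiabelian variety is the product of those of the two sides. If the torus lies entirely on one side and the abelian part on the other, then $\theta(a,b)=0$. Three cases remain.

\begin{enumerate}
\item $i=1$, with one loop on the split side. That side is now rigid, so $e=\psi^4$ at the attaching point on the other side. If the second new node is separating, it cuts off a null component of genus one. This component is free unless it carries the attaching point, in which case it has two special points and $\psi^4=0$. If the second node is a loop, we get $2$ times the integral in Proposition~\ref{prop:etale} with $k=2$, once with weights $(a,a)$ and once with $(b,b)$. The period is $2A_1+(N/2-2)A_2=K/2$.

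\item $i=g-1$, with one loop on the split side. The other side has genus two. If its node is separating, one of its two components is free. If its node is a loop, we use $\int_{\Rbar_{1,3}}\psi^3=\frac3{24}$ and the dilaton equation $\langle\psi_0\rangle_{(0,a,-a)}=2hCa^{2h}$. They give $w=-2\cdot\frac3{24}\cdot2hC\,(a^{2h}+b^{2h})$, so the period is $-1$.

\item $i=g$, with two loops on the split side. Since $\int_{\Rbar_{1,1}}\psi=\frac3{24}$, we get $w=-\frac18\langle\psi_0^3\rangle_{(0,a,-a,b,-b)}$. The string and dilaton equations give $w(1,0)=-hC/4$. By Lemma~\ref{lem:zero}, the period is $-\frac12$.
\end{enumerate}

Since $\frac32K-\frac32=(h+1)(2+N/4)$, the contributions add up to
\begin{equation}\label{eq:bracket}
(h+1)\Big(2+\frac N4-\frac{2\nu}{15}\Big)-\frac{992}{1575}\Big(1-\frac{16}N\Big)\nu .
\end{equation}
This is the bracket in Theorem~B.
\end{proof}

\begin{corollary}\label{cor:open}
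If $g\geq8$, then $\Per_f(\ch_5(\EE)\cdot[\PP_g])\neq0$ for every eigenform $f\in S_{2g}(\SL_2(\ZZ))$, and $[\PP_g]\in H^*(\A_g)$ is non-tautological.
\end{corollary}

\begin{proof}
We have $h\geq6$, so Deligne's bound $|a_2|\leq2^{g+1/2}$ gives $0<\nu<1.03\,N$. Hence \eqref{eq:bracket} exceeds
\[
N\left[7\Big(\frac14-\frac{2.06}{15}\Big)-\frac{992}{1575}\cdot1.03\right]>\frac N{10}.
\]
Eigenforms of weight $2g$ exist for all $g\geq8$. By Proposition~\ref{prop:period}, the class $\ch_5(\EE)\cdot[\PP_g]$ is non-tautological, and therefore so is $[\PP_g]$.
\end{proof}

\subsection{The Prym class on the indecomposable locus}

The complement of $\A_g^{\mathrm{ind}}$ is the union of the images of the products $\A_i\times\A_{g-i}$. Classes supported there can have nonzero periods, but these depend on $f$ only through $\ell$.

\begin{proposition}\label{prop:ind}
If $g=12$ or $g\geq14$, then $[\PP_g]\in H^*(\A_g^{\mathrm{ind}})$ is non-tautological.
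\end{proposition}

\begin{proof}
Suppose it is tautological. By \cite{Deligne}, the class $\ch_5(\EE)\cdot[\PP_g]$ on $\A_g$ is then a tautological class plus pushforwards of pure classes from the products $\A_i\times\A_{g-i}$ with $1\leq i\leq g/2$.

Apply Lemma~\ref{lem:push} to $W=\Abar_i\times\Abar_{g-i}$. The class $\Lambda$ vanishes on a stratum $F$ unless the first factor is a torus there. If $i=2$, this forces $\theta(a,b)=0$. If $i=1$, the second part of the lemma applies, and $w$ is a combination of $a^{2h}$ and $b^{2h}$. Thus $\Per_f(\ch_5(\EE)\cdot[\PP_g])/\ell$ is independent of the eigenform $f$.

The coefficient of $\nu$ in \eqref{eq:bracket} is nonzero. So all eigenforms have the same $a_2$, and $T_2$ acts on $S_{2g}(\SL_2(\ZZ))$ as a scalar. For $g=12$ or $g\geq14$, however, this space contains a form $q^2+O(q^3)$, and $T_2$ sends it to $q+O(q^2)$. This is a contradiction.
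\end{proof}

Corollary~\ref{cor:open} and Proposition~\ref{prop:ind} together prove Theorem~A.

\end{document}
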